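\documentclass[a4paper, reqno, 11pt]{amsart}

\usepackage{amsthm,amsfonts,amssymb,amsmath}
\usepackage[margin=1.25in]{geometry}

\def\ge{\geqslant}
\def\le{\leqslant}
\def\G{\Gamma}
\def\L{\Lambda}
\def\e{\varepsilon}
\def\<{\langle}
\def\>{\rangle}

\newcommand{\BC}{\mathbb{C}}
\newcommand{\BF}{\mathbb{F}}
\newcommand{\BZ}{\mathbb{Z}}
\newcommand{\CA}{\mathcal{A}}
\newcommand{\CO}{\mathcal{O}}
\newcommand{\CT}{\mathcal{T}}
\newcommand{\fkn}{\mathfrak{n}}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\im}{im}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\numberwithin{theorem}{section}

\begin{document}

\title{On the expansion of groups generated by root subgroups}
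\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider finite linear groups generated by $r$ root subgroups $\{1+tX\}$, $X^2=0$, in arbitrary relative position, where $t$ runs over $\BF_q$ or over the integers of a local field with residue field $\BF_q$. We prove that the average over their product has norm at most $3r^{3/2}/\sqrt q$ in every nontrivial irreducible representation. The bound involves neither the size of the matrices nor the ring of their entries. It follows that for $p>4(r-1)^2$, any $r$ elements of $GL_N(\bar\BF_p)$ with $(g-1)^2=0$ are expanding generators of the group they generate, uniformly in $N$. As applications, we obtain a form of super-approximation for all ideals that is uniform in the rank, and we show that for $p\ge 67$, five random conjugates of such an element of maximal rank give an expander Cayley graph of $SL_N(\BF_{p^f})$ as $N\to\infty$.
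\end{abstract}

\maketitle

\section*{Introduction}

\subsection{} Fix a non-archimedean local field $F$ of either characteristic. Write $\CO$ for its ring of integers, $\varpi$ for a uniformizer and $q$ for the order of $\CO/\varpi$.

To compute the connected components of basic affine Deligne--Lusztig varieties, He and Zhou \cite[\S5, \S6]{HZ} turn a geometric question into a question about generators. The $\sigma$-centralizer is generated by an Iwahori subgroup, by elements of length zero, and by elements built from affine root subgroups. Each element of the last kind moves the base point along a curve in the variety. So the connectedness of the variety comes down to the connectedness of a coset graph. For $p$-adic $F$, the connected components are now known in general by the work of Gleason, Lim and Xu \cite{GLX}.

This paper is about the quantitative question behind that argument. A group generated by root subgroups gives a connected graph; how well connected is it? For the root subgroups of a system of simple roots, two of them usually generate a small nilpotent group, and one can use the criteria for property (T) in \cite{DJ}, \cite{EJ} and \cite{Ka2}. For root subgroups in arbitrary position there need be no short relations at all between them. We show that for finite linear groups the question nevertheless has a uniform answer.

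\subsection{}\label{setting} Let $R$ be an associative unital $\CO$-algebra with finitely many elements, for example $M_N(\BF_{q^f})$ or $M_N(\CO/\varpi^k)$. A {\it root subgroup} of $R^\times$ is a subgroup of the form
$$U_X=\{1+tX;\ t\in\CO\},\qquad X\in R,\quad X^2=0.$$
In a matrix algebra, $X$ may have any rank. We consider subgroups $U_1,\cdots,U_r$ of $R^\times$ in either of the following situations.

\begin{itemize}
\item[(I)] Every $U_i$ is a root subgroup.
\item[(II)] $\varpi R=0$, and every $U_i$ is the unit group of a two-dimensional $\BF_q$-subalgebra of $R$.
\end{itemize}

Situation (II) includes the groups generated by the scalars and the $\BF_q$-points of a minuscule cocharacter of $GL_N$.

Let $\G$ be the subgroup of $R^\times$ generated by $U_1,\cdots,U_r$. We make no assumption on $\G$. For a unitary representation $\rho$ of $\G$, let $P_i=|U_i|^{-1}\sum_{u\in U_i}\rho(u)$ be the projection onto the $U_i$-fixed vectors. Our first main result is the following.

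\begin{theorem}\label{main1}
In every nontrivial irreducible unitary representation of $\G$,
$$\|P_1P_2\cdots P_r\|\le \frac{3\,r^{3/2}}{\sqrt q}.$$
\end{theorem}

Thus for any square-zero matrices $X_1,\cdots,X_r$ over $\bar\BF_q$, of any size, and any nontrivial irreducible $\rho$, the operator norm satisfies
$$\Big\|\sum_{t_1,\cdots,t_r\in\BF_q}\rho\big((1+t_1X_1)\cdots(1+t_rX_r)\big)\Big\|\le 3\,r^{3/2}\,q^{r-\frac12}.$$
This is a non-abelian estimate of Lang--Weil type whose constant is independent of the dimension of the group. The power of $q$ is optimal: for the two simple root subgroups of $GL_3(\BF_q)$, one has $\|P_1P_2\|=q^{-1/2}$ in the Heisenberg representation.

\subsection{} Our second main result is a spectral gap. It allows $r$ to be unbounded, provided that most pairs of the subgroups commute. Set $\e=2/\sqrt q$ if we are in situation (I) and $\varpi R=0$, and $\e=3/\sqrt q$ otherwise.

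\begin{theorem}\label{main2}
Suppose that each $U_i$ commutes elementwise with all but at most $\Delta$ of the others. (One may always take $\Delta=r-1$.) Then for every vector $v$ in a unitary representation of $\G$ without nonzero fixed vectors,
$$\sum_{i=1}^r\|v-P_iv\|^2\ge(1-\Delta\e)\|v\|^2.$$
\end{theorem}

\subsection{} We turn to the applications. Call an element $g$ of a ring {\it quadratic unipotent} if $(g-1)^2=0$.

\begin{corollary}\label{cor1}
Let $p>4(r-1)^2$ be a prime. Let $g_1,\cdots,g_r$ be quadratic unipotent elements of a finite $\BF_p$-algebra, or of $M_N(\bar\BF_p)$ for some $N$, and let $\G=\<g_1,\cdots,g_r\>$. Then in every unitary representation $\rho$ of $\G$ without nonzero fixed vectors,
$$\sum_{i=1}^r\|\rho(g_i)v-v\|^2\ge\frac{16}{p^2}\Big(1-\frac{2(r-1)}{\sqrt p}\Big)\|v\|^2.$$
Hence for fixed $p$ and $r$, all the Cayley graphs so obtained form a single expander family, and their diameters are $O_{p,r}(\log|\G|)$.
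\end{corollary}

For instance, if $p\ge17$ is fixed, then {\it every} generating triple of quadratic unipotent elements of $SL_N(\BF_{p^f})$ or $Sp_{2N}(\BF_{p^f})$ is expanding, uniformly in $N$ and $f$. The corollary also shows that a group generated by $r$ quadratic unipotent elements of an arbitrary $\BF_p$-algebra, commutative or not, has property $(\tau)$ with respect to the congruence subgroups given by all the ideals of finite index.

The factor $p^{-2}$ is forced by the cyclic group of order $p$. It disappears when the generators come from copies of $SL_2$, and then all moduli without small prime factors are allowed. Let $u^+$ and $u^-$ be the two standard unipotent generators of $SL_2(\BZ)$.

\begin{corollary}\label{cor2}
There is an absolute constant $\kappa>0$ with the following property. Let $n$ be a positive integer whose prime factors are all at least $128r^2$, and let $R$ be a finite $\BZ/n$-algebra. Let $\phi_1,\cdots,\phi_r:SL_2(\BZ/n)\to R^\times$ be homomorphisms such that the elements $\phi_i(u^\pm)$ are quadratic unipotent, and let $\G$ be the group generated by their images. Then in every unitary representation $\rho$ of $\G$ without nonzero fixed vectors,
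$$\sum_{i,\pm}\|\rho(\phi_i(u^\pm))v-v\|^2\ge\kappa\|v\|^2.$$
\end{corollary}

Since expansion is automatic, a random construction only has to generate the desired group. This gives random expanders in unbounded rank.

\begin{theorem}\label{random}
Let $p\ge67$ be a prime. Let $u\in SL_N(\BF_{p^f})$ be quadratic unipotent, with $u-1$ of rank $\lfloor N/2\rfloor$, and let $u_1,\cdots,u_5$ be independent uniformly random conjugates of $u$. With probability tending to $1$ as $N\to\infty$, uniformly in $f$, the elements $u_1,\cdots,u_5$ generate $SL_N(\BF_{p^f})$ and the spectral gap of their Cayley graph is at least a positive constant depending only on $p$.
\end{theorem}

\subsection{} Let us compare these results with earlier work.

In bounded rank, the method of Bourgain and Gamburd \cite{BG} gives expansion for random generators \cite{BGGT} and for congruence quotients of a fixed linear group; see \cite{SV}, and \cite{LS} in positive characteristic. The constants depend on the rank in the first case and on the group in the second.

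In unbounded rank, $SL_N(\BF_p)$ has generating sets of bounded size that do not expand \cite{LW}. Kassabov \cite{Ka1} constructed particular generating sets that do; see also \cite{KLN} and \cite{EJ}. These constructions use the commutator relations of a root system. For random generators \cite{EbJ}, and for generating sets containing a transvection \cite{Eb}, the cited works give polynomial bounds for the diameter, which are weaker than expansion of the Cayley graph. Our hypothesis is a condition on each generator separately, and it imposes no relation between them.

\subsection{} The proof rests on three ingredients.

\begin{itemize}
\item The free product of two quadratic algebras is an order in a quaternion algebra over a rational function field. So {\it any two} of the $U_i$, in any dimension, generate a quotient of a congruence quotient of a form of $GL_2$. Modulo $\varpi$, their coset graph is a finite piece of a quotient of the Bruhat--Tits tree, and Drinfeld's proof of the Ramanujan conjecture \cite{Dr} applies. The use of such finite pieces is due to Morgenstern \cite{Mo1}, \cite{Mo2}.

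\item Modulo higher powers of $\varpi$, and in particular in mixed characteristic, the tree is replaced by an argument with characters of an abelian normal subgroup. It is modeled on the proofs of relative property (T) by Burger \cite{Bu} and Shalom \cite{Sh}.

\item Projections that are pairwise almost orthogonal, away from their common range, have a joint spectral gap. This principle is due to Dymara and Januszkiewicz \cite{DJ} in group theory, with refinements in \cite{EJ} and \cite{Ka2}. We use the short form of it that comes from spin chains \cite{Kn}, \cite{FNW}.
\end{itemize}

The new point is that the first two ingredients supply the hypothesis of the third for every pair of subgroups at once. No structure theory of $\G$ is needed.

\subsection{} We should state the limits of the paper. The results concern finite groups, and they add nothing to the description of the connected components of affine Deligne--Lusztig varieties. One would like Theorem \ref{main1} for one-parameter subgroups with Jordan blocks of any bounded size, and Theorem \ref{random} for uniformly random elements. We prove neither. The first ingredient already fails for $X^3=0$.

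Some restriction is necessary. Every element of order $p$ in an $\BF_p$-algebra satisfies $(g-1)^p=0$, while the finite quotients of the virtually free group $\BZ/p*\BZ/p$ do not form an expander family. For $p=2$, this example also shows that Corollary \ref{cor1} needs a lower bound on $p$.

\section{Preliminaries}

\subsection{} Representations of finite groups are complex and unitary. All our inequalities pass to orthogonal direct sums, so we may take the representations to be finite-dimensional. For a subgroup $U$, we write $P_U$ for the projection onto the $U$-fixed vectors. Note that $\|P_UP_V\|$ is the least $\e\ge0$ such that $|\<v,w\>|\le\e\|v\|\|w\|$ for all $U$-fixed $v$ and all $V$-fixed $w$.

For subgroups $U,V$ of a finite group, let $c(U,V)$ be the maximum of $\|P_UP_V\|$ over the nontrivial irreducible representations of $\<U,V\>$. If this group is trivial, we set $c(U,V)=0$.

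\begin{lemma}\label{transfer}
Let $U,V$ be subgroups of a finite group $G$. Suppose that $\|P_UP_V\|\le\e$ in every nontrivial irreducible representation of $G$. Then $c(\phi(U),\phi(V))\le\e$ for every homomorphism $\phi$ defined on $\<U,V\>$.
\end{lemma}

\begin{proof}
We may assume that $\e<1$. If $\<U,V\>\neq G$, then the permutation representation on $G/\<U,V\>$ has a nontrivial irreducible constituent. By Frobenius reciprocity, this constituent has a nonzero vector fixed by $U$ and $V$, which contradicts $\e<1$. So $\<U,V\>=G$. A nontrivial irreducible representation of $\phi(G)$ pulls back to one of $G$, and the lemma follows.
\end{proof}

\begin{lemma}\label{two}
Suppose that $c(U,V)\le\e$. In any representation of a finite group containing $U$ and $V$, the projections $Q_U=1-P_U$ and $Q_V=1-P_V$ satisfy

(1) $Q_UQ_V+Q_VQ_U\ge-\e(Q_U+Q_V)$;

(2) $\|P_UP_V-P_VP_U\|\le\e$.
\end{lemma}

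\begin{proof}
By Jordan's theorem on pairs of subspaces, the space is an orthogonal sum of lines and planes stable under $P_U$ and $P_V$, where on each plane the two projections have rank one and their images meet at an angle $\theta\in(0,\pi/2)$. On the lines the projections commute and both statements are clear.

The planes are orthogonal to the $\<U,V\>$-fixed vectors, so $\cos\theta\le\e$. On such a plane, $Q_U+Q_V$ has eigenvalues $1\pm\cos\theta$. Thus $(Q_U+Q_V)^2\ge(1-\e)(Q_U+Q_V)$, which is (1). The commutator has norm $\cos\theta\sin\theta$, which gives (2).
\end{proof}

\subsection{}\label{tree} Let $K=\BF_q(z)$, $K_\infty=\BF_q((z^{-1}))$ and $\CO_\infty=\BF_q[[z^{-1}]]$. These are unrelated to the field $F$, except that the residue field is the same. Let $\CT$ be the set of vertices of the Bruhat--Tits tree of $PGL_2(K_\infty)$, i.e., of homothety classes of $\CO_\infty$-lattices in $K_\infty^2$. The tree is $(q+1)$-regular, and we call the two classes of its bipartition the {\it types}.

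Let $D$ be a quaternion algebra over $K$, possibly split, with an isomorphism $D\otimes_KK_\infty\cong M_2(K_\infty)$. Let $\CA$ be an $\BF_q[z]$-order in $D$. A {\it congruence subgroup} is a subgroup of $\CA^\times$ that contains $\CA^\times\cap(1+m\CA)$ for some nonzero $m\in\BF_q[z]$. The elements of $\CA^\times$ have determinant in $\BF_q^\times$. So they preserve the types, and an element that fixes a vertex stabilizes every lattice in the corresponding class.

For a congruence subgroup $\L'$, let $L^2(\L'\backslash\CT)$ be the $L^2$-space for the measure that gives the orbit of $v$ the mass $1/|\L'_v|$. The adjacency operator $(Tf)(v)=\sum_{v'\sim v}f(v')$ is bounded and self-adjoint on it. We need the following form of the Ramanujan conjecture.

\begin{theorem}[Drinfeld]\label{ramanujan}
The norm of $T$ is at most $2\sqrt q$ on the orthogonal complement in $L^2(\L'\backslash\CT)$ of the functions that are constant on each type.
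\end{theorem}

We recall how this follows from \cite{Dr}; the case $\CA=M_2(\BF_q[z])$ is treated in \cite{Mo1}. The space $L^2(\L'\backslash PGL_2(K_\infty))$ embeds in the space of square-integrable functions on $D^\times\backslash(D\otimes_K\mathbb{A}_K)^\times/K_\infty^\times$. The infinite-dimensional representations in the discrete spectrum of the latter are cuspidal, or transfer to cuspidal representations of $GL_2$ by \cite{JL}. They are tempered at $\infty$ by \cite{Dr}. The continuous spectrum, which occurs only for split $D$, consists of unitary principal series \cite{MW} and is also tempered. On a tempered spherical representation, the eigenvalue of $T$ lies in $[-2\sqrt q,2\sqrt q]$. The one-dimensional representations give the eigenvalues $\pm(q+1)$, and their spherical vectors are constant on each type.

\section{Pairs of subgroups over a finite field}

\subsection{} We first extract an estimate for finite groups from Theorem \ref{ramanujan}.

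Let $\L$ be a congruence subgroup and let $v_0,v_1\in\CT$ be adjacent, with stabilizers $U,V$ in $\L$. Set $Z=U\cap V$. We call an edge {\it stray} if it joins a vertex of $\L v_0$ to a vertex of $\L v_1$, but does not lie in the $\L$-orbit of the edge $v_0v_1$.

\begin{lemma}\label{piece}
Suppose that $[U:Z]\ge d$ and $[V:Z]\ge d$, and that every vertex lies on at most $e$ stray edges. Let $\L'$ be a normal congruence subgroup of $\L$ with $\L'\cap U=\L'\cap V=1$. Then in every nontrivial irreducible representation of $G=\L/\L'$,
$$\|P_UP_V\|\le\frac{2\sqrt q+e}{d}.$$
\end{lemma}

\begin{proof}
It suffices to treat the right regular representation on the functions on $G$ with sum zero. Let $f_0$ and $f_1$ be such functions, invariant on the right under $U$ and $V$ respectively.

Since $\L'$ is normal, it acts freely on $\L v_0$ and on $\L v_1$. The quotients are $G/U$ and $G/V$, and each of their points has mass $1$. Extending by zero, we regard $f_i$ as an element $\tilde f_i$ of $L^2(\L'\backslash\CT)$. It is supported on one type and has sum zero. So Theorem \ref{ramanujan} gives
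$$|\<T\tilde f_0,\tilde f_1\>|\le2\sqrt q\,\|\tilde f_0\|\|\tilde f_1\|.$$

Now $\<T\tilde f_0,\tilde f_1\>$ is a sum over the $\L'$-orbits of edges joining $\L v_0$ to $\L v_1$. The orbits that are not stray are indexed by $G/Z$, and they contribute $\sum_{\gamma\in G/Z}f_0(\gamma)\overline{f_1(\gamma)}$. By the Cauchy--Schwarz inequality, the stray orbits contribute at most $e\|\tilde f_0\|\|\tilde f_1\|$ in absolute value. Finally $\|\tilde f_i\|^2\le d^{-1}\sum_{\gamma\in G/Z}|f_i(\gamma)|^2$. Therefore
$$\Big|\sum_{G/Z}f_0\bar f_1\Big|\le\frac{2\sqrt q+e}{d}\Big(\sum_{G/Z}|f_0|^2\Big)^{1/2}\Big(\sum_{G/Z}|f_1|^2\Big)^{1/2},$$
as required.
\end{proof}

\subsection{} Let $A=\BF_q[a]$ and $B=\BF_q[b]$ be two-dimensional $\BF_q$-algebras, with $a^2=\alpha_1a+\alpha_0$ and $b^2=\beta_1b+\beta_0$. Let $\CA$ be their free product over $\BF_q$. It is spanned by the alternating words $1,a,b,ab,ba,aba,\cdots$. Part (1) of the next lemma is classical. We prove it together with the rest.

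\begin{lemma}\label{free}
(1) The algebra $\CA$ is an $\BF_q[z]$-order in a quaternion algebra over $K$ that splits over $K_\infty$.

(2) There are adjacent vertices $v_0,v_1$ whose stabilizers in $\CA^\times$ are $A^\times$ and $B^\times$, and $A^\times\cap B^\times=\BF_q^\times$.

(3) If $m\in\BF_q[z]$ is not constant, then $m\CA\cap A=m\CA\cap B=0$.
\end{lemma}

\begin{proof}
Let $w$ be a variable. We map $\CA$ to $M_2(\BF_q((w^{-1})))$ by
$$a\longmapsto\begin{pmatrix}\alpha_1&1\\ \alpha_0&0\end{pmatrix},\qquad b\longmapsto\begin{pmatrix}0&\beta_0w^{-1}\\ w&\beta_1\end{pmatrix}.$$
Give $w^jE_{11}$ and $w^jE_{22}$ the degree $2j$, give $w^jE_{12}$ the degree $2j+1$, and give $w^jE_{21}$ the degree $2j-1$. Degrees add under nonzero products. The terms of highest degree in $a$ and $b$ are $E_{12}$ and $wE_{21}$, both of degree $1$. So the leading terms of the alternating words are
$$1,\quad w^jE_{12},\quad w^{j+1}E_{21},\quad w^{j+1}E_{11},\quad w^{j+1}E_{22}\qquad(j\ge0),$$
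and these are linearly independent over $\BF_q$. Hence

(a) \quad The map is injective, and the degree of a nonzero element of $\CA$ is the greatest length of an alternating word that occurs in it.

Set $z=\tr(ab)=w+\alpha_0\beta_0w^{-1}$. Then $\BF_q((w^{-1}))=K_\infty$. The Cayley--Hamilton theorem gives
$$ab+ba=z+\beta_1a+\alpha_1b-\alpha_1\beta_1.$$
Thus $z\in\CA$, and $\CA$ is spanned over $\BF_q[z]$ by $1,a,b,ab$. The leading terms of these four elements are independent over $\BF_q[w,w^{-1}]$, so the elements form a basis of $M_2(K_\infty)$. This proves (1).

Let $v_i$ be the class of the lattice $L_i=\CO_\infty\oplus w^i\CO_\infty$. The ring $\End(L_0)$ consists of the matrices of degree at most $1$ whose term of degree $1$ is a multiple of $E_{12}$. The ring $\End(L_1)$ has the same description with $wE_{21}$ in place of $E_{12}$. By (a), we have $\CA\cap\End(L_0)=A$, $\CA\cap\End(L_1)=B$ and $A\cap B=\BF_q$. This proves (2). A nonzero element of $m\CA$ has degree at least $2$, which proves (3).
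\end{proof}

\begin{proposition}\label{pairII}
Let $A$ and $B$ be two-dimensional subalgebras of a finite $\BF_q$-algebra $R$. Then $c(A^\times,B^\times)\le 2/(\sqrt q-1)$. In particular $c(A^\times,B^\times)\le3/\sqrt q$.
\end{proposition}

\begin{proof}
The inclusions give a homomorphism $\CA\to R$. As $R$ is finite, it kills a nonconstant polynomial $m\in\BF_q[z]$. Set $\L=\CA^\times$ and $\L'=\L\cap(1+m\CA)$. We obtain a homomorphism $\L/\L'\to R^\times$.

By Lemma \ref{free}, we may apply Lemma \ref{piece} with $U=A^\times$, $V=B^\times$ and $Z=\BF_q^\times$. The indices $[U:Z]$ and $[V:Z]$ lie in $\{q-1,q,q+1\}$, so we take $d=q-1$. At least $q-1$ of the $q+1$ edges at $v_0$ lie in the orbit of $v_0v_1$, and the same holds at $v_1$, so we take $e=2$. Since $(2\sqrt q+2)/(q-1)=2/(\sqrt q-1)$, the first statement follows from Lemma \ref{transfer}. The second follows from the first if $q\ge9$, and is trivial otherwise.
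\end{proof}

\section{Pairs of root subgroups in equal and mixed characteristic}

In this section, $R$ is any finite $\CO$-algebra. We prove the following.

\begin{proposition}\label{pairI}
Let $X,Y\in R$ with $X^2=Y^2=0$. Then $c(U_X,U_Y)\le\sqrt{8/q}$. If $\varpi R=0$, then $c(U_X,U_Y)\le2/\sqrt q$.
\end{proposition}

\subsection{Reduction to $SL_2$}\label{reduction} Choose $k\ge1$ with $\varpi^kR=0$, taking $k=1$ if $\varpi R=0$. Since $R$ is finite, there is a nonconstant monic polynomial $m\in\CO[z]$ with $m(XY+YX)=0$. For $j\ge1$, set $S_j=\CO[z]/(\varpi^j,zm)$ and
$$G_j=\Big\{g\in SL_2(S_j);\ g\equiv\begin{pmatrix}1&*\\0&1\end{pmatrix}\bmod z\Big\}.$$
Let $x(t)=1+tE_{12}$ and $y(t)=1+tzE_{21}$. We write $U$ and $V$ for the images of $x(\CO)$ and $y(\CO)$ in $G_j$. We show that

(a) \quad There is a homomorphism from the subgroup $\<U,V\>$ of $G_k$ to $R^\times$ that maps $U$ onto $U_X$ and $V$ onto $U_Y$.

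Let $\CA_\CO\subset M_2(\CO[z])$ be the ring of matrices whose reduction modulo $z$ is upper triangular with equal diagonal entries. The alternating words in $E_{12}$ and $zE_{21}$ form an $\CO$-basis of $\CA_\CO$. So $\CA_\CO$ is the universal $\CO$-algebra generated by two elements of square zero, and there is a homomorphism $\CA_\CO\to R$ with $E_{12}\mapsto X$ and $zE_{21}\mapsto Y$. It sends the scalar $z$ to $XY+YX$.

Suppose that $\varpi^kg+zmh\in\CA_\CO$, where $g,h\in M_2(\CO[z])$. We have $zh\in\CA_\CO$. Thus $\varpi^kg\in\CA_\CO$, and so $g\in\CA_\CO$. Hence $\varpi^kg+m\cdot zh$ maps to zero in $R$. The homomorphism therefore factors through the image of $\CA_\CO$ in $M_2(S_k)$, and (a) follows.

By (a) and Lemma \ref{transfer}, it remains to bound $\|P_UP_V\|$ in the nontrivial irreducible representations of $G_k$.

\subsection{} We begin with the group $G_1$.

\begin{lemma}\label{level1}
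In every nontrivial irreducible representation of $G_1$, we have $\|P_UP_V\|\le2/\sqrt q$.
\end{lemma}

\begin{proof}
We use \S\ref{tree} with $\CA=M_2(\BF_q[z])$. Let $\L$ be the group of elements of $SL_2(\BF_q[z])$ that are upper triangular and unipotent modulo $z$. The group $SL_2(S_1)$ is generated by elementary matrices, so $\L\to G_1$ is surjective. Its kernel $\L'$ is a congruence subgroup.

Let $v_i$ be the class of $\CO_\infty\oplus z^i\CO_\infty$. The stabilizers of $v_{-1},v_0,v_1,v_2$ in $\L$ are respectively
$$x(\BF_q+\BF_qz),\qquad x(\BF_q),\qquad y(\BF_q),\qquad y(\BF_q+\BF_qz).$$
The two middle groups meet each other trivially, and they meet $\L'$ trivially because $m$ is not constant. The neighbors of $v_0$ are $v_{-1}$ and the $q$ vertices $x(t)v_1$. Comparing the orders of the stabilizers, we see that $v_{-1}\notin\L v_1$. So there are no stray edges. The statement is now Lemma \ref{piece} with $d=q$ and $e=0$.
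\end{proof}

\subsection{} Let $j\ge2$. The reduction map $G_j\to G_{j-1}$ is surjective. Indeed, an element of $G_{j-1}$ lifts to $SL_2(S_j)$ by smoothness, and the value of the lift at $z=0$ can be corrected by a constant matrix in the kernel of $SL_2(\CO/\varpi^j)\to SL_2(\CO/\varpi^{j-1})$. Let $N_j$ be the kernel of $G_j\to G_{j-1}$.

\begin{lemma}\label{higher}
In every irreducible representation of $G_j$ that is nontrivial on $N_j$, we have $\|P_UP_V\|\le\sqrt{8/q}$.
\end{lemma}

\begin{proof}
The ring $S_j$ is free over $\CO/\varpi^j$. So $Z\mapsto1+\varpi^{j-1}Z$ identifies $N_j$ with the additive group of the $\BF_q$-subspace $\fkn\subset M_2(S_1)$ spanned by
$$e_i=z^iE_{12},\qquad f_i=z^{i+1}E_{21},\qquad h_i=z^{i+1}(E_{11}-E_{22})\qquad(i\ge0).$$
The group $G_j$ acts on $\fkn$ through $G_1$. For $t\in\BF_q$ we have
\begin{align*}
\Ad(x(t))e_i&=e_i, & \Ad(x(t))f_i&=f_i+th_i-t^2e_{i+1},\\
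\Ad(y(t))f_i&=f_i, & \Ad(y(t))e_i&=e_i-th_i-t^2f_{i+1}.
\end{align*}

Fix a nontrivial additive character $\psi$ of $\BF_q$. The characters of $N_j$ are the $\psi\circ\xi$, where $\xi$ runs over the linear forms on $\fkn$. Let $a(\xi)$ be the least $i$ with $\xi(e_i)\neq0$, and let $b(\xi)$ be the least $i$ with $\xi(f_i)\ne0$. We allow the value $\infty$. Set $\Omega=\{\xi;\ b(\xi)<a(\xi)\}$. We show that

(a) \quad If $\xi\neq0$ and $\xi(e_0)=0$, then $\xi\circ\Ad(x(t))\in\Omega$ for all but at most two $t\in\BF_q$.

The number $a=a(\xi)\ge1$ is unchanged by $\Ad(x(t))$. If $a<\infty$, take $i=a-1$. If $a=\infty$, take any $i$ such that $\xi(f_i)$ or $\xi(h_i)$ is nonzero. In both cases $i<a$, and
$$\xi(\Ad(x(t))f_i)=\xi(f_i)+t\xi(h_i)-t^2\xi(e_{i+1})$$
is a nonzero polynomial in $t$ of degree at most $2$. This proves (a). Exchanging the roles of $e_i$ and $f_i$, we get

(b) \quad If $\xi\neq0$ and $\xi(f_0)=0$, then $\xi\circ\Ad(y(t))\notin\Omega$ for all but at most two $t\in\BF_q$.

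Let $v$ and $v'$ be unit vectors fixed by $U$ and $V$ respectively. Write $v=\sum_\xi v_\xi$ and $v'=\sum_\xi v'_\xi$ as sums of eigenvectors for $N_j$. Since $N_j$ is normal and acts nontrivially on an irreducible representation, $\xi=0$ does not occur.

The vector $v$ is fixed by $x(\varpi^{j-1}\CO)$, which corresponds to $\BF_qe_0\subset\fkn$. So $v_\xi=0$ unless $\xi(e_0)=0$. Moreover $\|v_\xi\|$ is constant on the $U$-orbits. Averaging over $t$ and using (a), we find
$$\sum_{\xi\notin\Omega}\|v_\xi\|^2=\sum_\xi\|v_\xi\|^2\cdot\frac{\#\{t\in\BF_q;\ \xi\circ\Ad(x(t))\notin\Omega\}}{q}\le\frac2q.$$
In the same way, (b) gives $\sum_{\xi\in\Omega}\|v'_\xi\|^2\le2/q$. We split $\<v,v'\>=\sum_\xi\<v_\xi,v'_\xi\>$ into the sums over $\Omega$ and over its complement. By the Cauchy--Schwarz inequality, each has absolute value at most $\sqrt{2/q}$.
\end{proof}

\subsection{Proof of Proposition \ref{pairI}} Take a nontrivial irreducible representation of $G_k$, and let $j\ge1$ be minimal such that it factors through $G_j$. If $j=1$, we apply Lemma \ref{level1}. If $j\ge2$, we apply Lemma \ref{higher}. The second case does not occur when $k=1$. The proposition follows by \S\ref{reduction}.

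\section{Passing from two subgroups to several}

\subsection{} The next statement is valid for any finite group. The proof of part (1) follows \cite{Kn} and \cite{FNW}.

\begin{proposition}\label{many}
Let $\G$ be a finite group generated by subgroups $U_1,\cdots,U_r$, with $c(U_i,U_j)\le\e$ for all $i\neq j$. Suppose that each $U_i$ commutes elementwise with all but at most $\Delta$ of the others. Then in every representation of $\G$ without nonzero fixed vectors,

(1) $\sum_i\|v-P_iv\|^2\ge(1-\Delta\e)\|v\|^2$ for all $v$;

(2) $\|P_1\cdots P_r\|\le r^{3/2}\e$.
\end{proposition}

\begin{proof}
(1) Set $Q_i=1-P_i$ and $H=\sum_iQ_i$. Then
$$H^2=H+\sum_{i<j}(Q_iQ_j+Q_jQ_i).$$
If $U_i$ and $U_j$ commute, then $Q_iQ_j$ is a projection and the corresponding term is nonnegative. Each of the other terms is at least $-\e(Q_i+Q_j)$ by Lemma \ref{two} (1). Hence $H^2\ge(1-\Delta\e)H$. The operator $H$ is nonnegative, and its kernel is the space of $\G$-fixed vectors, which is zero. So every eigenvalue of $H$ is at least $1-\Delta\e$. This is the assertion, because $\<Hv,v\>=\sum_i\|Q_iv\|^2$.

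(2) If $(r-1)\e>1/2$, then $r\ge 2$ and $r^{3/2}\e>r^{3/2}/(2r-2)>1$, so there is nothing to prove. Suppose that $(r-1)\e\le1/2$. Let $v'=P_1\cdots P_rv$. In the expression $Q_iv'$, we move $Q_i$ to the right past $P_1,\cdots,P_{i-1}$, and use $Q_iP_i=0$. By Lemma \ref{two} (2), each move produces an error of norm at most $\e\|v\|$. Thus $\|Q_iv'\|\le(i-1)\e\|v\|$. By (1) with $\Delta=r-1$,
$$\frac12\|v'\|^2\le\sum_{i=1}^r\|Q_iv'\|^2\le\frac{r^3}{3}\e^2\|v\|^2.$$
This proves (2).
\end{proof}

\subsection{Proof of Theorems \ref{main1} and \ref{main2}} Let $\e$ be as in Theorem \ref{main2}. We have $c(U_i,U_j)\le\e$, by Proposition \ref{pairI} in situation (I) and by Proposition \ref{pairII} in situation (II). Both theorems now follow from Proposition \ref{many}.

\subsection{} We record a consequence for the length of words.

\begin{corollary}
In the setting of \S\ref{setting}, suppose that $q\ge81r^6$. Then $\G=(U_1\cdots U_r)^n$ for every integer $n>4\log_q|\G|$.
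\end{corollary}

\begin{proof}
Let $M=P_1\cdots P_r$ act on the left regular representation. It fixes the constants, and by Theorem \ref{main1} it has norm at most $q^{-1/4}$ on their orthogonal complement. Hence $\<M^n\delta_1,\delta_\gamma\>\ge|\G|^{-1}-q^{-n/4}>0$ for every $\gamma\in\G$.
\end{proof}

\begin{remark}
In situation (I) with $\varpi R=0$, we have $|U_i|\le q$, so one needs $n\ge r^{-1}\log_q|\G|$. Thus the corollary is optimal up to a factor depending only on $r$.
\end{remark}

\section{Cayley graphs of bounded degree}

\subsection{Proof of Corollary \ref{cor1}} Finitely many matrices over $\bar\BF_p$ lie in a finite $\BF_p$-algebra. So we are in situation (I), with $\CO=\BZ_p$, $pR=0$ and $U_i=U_{g_i-1}=\<g_i\>$. An eigenvalue $\zeta\neq1$ of $\rho(g_i)$ is a $p$-th root of unity, so $|\zeta-1|\ge2\sin(\pi/p)\ge4/p$. Therefore
$$\|\rho(g_i)v-v\|^2\ge\frac{16}{p^2}\|v-P_iv\|^2.$$
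Now apply Theorem \ref{main2} with $\Delta=r-1$ and $\e=2/\sqrt p$. For the regular representation, the resulting inequality is a lower bound for the first nonzero eigenvalue of the Laplacian of the Cayley graph. Expansion and the bound on the diameter follow in the usual way; see \cite{Lu}.

\subsection{Proof of Corollary \ref{cor2}} Let $U_i^\pm$ be the cyclic group generated by $\phi_i(u^\pm)$. We show that

(a) \quad For any two $U,V$ of these $2r$ groups, $c(U,V)\le1/(4r)$.

Write $R=\prod_{p\mid n}R_p$, where $R_p$ is a finite $\BZ_p$-algebra. By the Chinese remainder theorem, $U=\prod_pU_p$ and $V=\prod_pV_p$, where $U_p$ and $V_p$ are root subgroups of $R_p^\times$. Hence $\<U,V\>=\prod_p\<U_p,V_p\>$. A nontrivial irreducible representation of this group is a tensor product with a nontrivial factor at some $p$, and $P_UP_V$ is the tensor product of the operators $P_{U_p}P_{V_p}$. By Proposition \ref{pairI}, its norm is at most $\sqrt{8/p}\le1/(4r)$. This proves (a).

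By (a) and Proposition \ref{many} (1) with $\Delta=2r-1$, we have
$$\sum_{i,\pm}\|v-P_{U_i^\pm}v\|^2\ge\frac12\|v\|^2.$$

Let $H_i$ be the image of $\phi_i$. Since $U_i^\pm\subset H_i$, we have $\|v-P_{U_i^\pm}v\|\le\|v-P_{H_i}v\|$. By Selberg's theorem \cite{Se}, the group $SL_2(\BZ)$ has property $(\tau)$ with respect to its congruence subgroups; see \cite[Chapter 4]{Lu}. In other words, there is an absolute constant $\kappa_0>0$ such that
$$\sum_\pm\|\rho(\phi_i(u^\pm))v-v\|^2\ge\kappa_0\|v-P_{H_i}v\|^2.$$
Summing over $i$, we obtain the corollary with $\kappa=\kappa_0/4$.

\section{Random generators in unbounded rank}

\subsection{} In this section $q=p^f$. Since $p\ge67>4\cdot4^2$, Corollary \ref{cor1} applies to $u_1,\cdots,u_5$. So Theorem \ref{random} follows from the next statement, which we prove by the standard method of fixed point ratios.

\begin{proposition}\label{generation}
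The probability that $u_1,\cdots,u_5$ generate $SL_N(\BF_q)$ tends to $1$ as $N\to\infty$, uniformly in $q$.
\end{proposition}

Let $G=PSL_N(\BF_q)$. We also write $u$ for the image of $u$ in $G$. For a subgroup $M$ of $G$, let $\pi_M$ be the proportion of the points of $G/M$ that are fixed by $u$. It equals the probability that a random conjugate of $u$ lies in $M$. We use two known results, both of which depend on the classification of finite simple groups. They are used only in this section.

\begin{itemize}
\item (Burness \cite[Theorem 1]{Bn}.) If $M$ is a maximal subgroup of $G$ that is not the stabilizer of a subspace, then an element $g$ of prime order fixes a proportion at most $|g^G|^{-1/2+O(1/N)}$ of the points of $G/M$. The implied constant is absolute.

\item (H\"as\"a \cite{Ha}.) The number of conjugacy classes of maximal subgroups of $G$ is $O(N^6+N\log\log q)$.
\end{itemize}

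\subsection{Proof of Proposition \ref{generation}} As $SL_N(\BF_q)$ is perfect, it suffices to generate $G$. The probability of failing to do so is at most
$$\sum_M[G:M]\,\pi_M^5,$$
where $M$ runs over representatives of the conjugacy classes of maximal subgroups.

First let $M$ be the stabilizer of a subspace of dimension $d$. By duality we may assume that $d\le N/2$. Set $X=u-1$ and $k=\lfloor N/2\rfloor$. We show that

(a) \quad The number of $X$-stable subspaces of dimension $d$ is at most $16(d+1)q^{d(N-d+1)/2}$.

Let $W$ be such a subspace. Set $W_1=XW\subset\im X$ and $W_2=W\cap\ker X\supset W_1$. If $\dim W_1=j$, then $\dim W_2=d-j$. A Grassmannian of dimension $n$ has between $q^n$ and $4q^n$ rational points. So there are at most $4q^{j(k-j)}$ choices for $W_1$, and then at most $4q^{(d-2j)(N-k-d+j)}$ choices for $W_2$. Finally $W/W_2$ is a complement to $\ker X/W_2$ in $X^{-1}(W_1)/W_2$, and there are $q^{j(N-k-d+j)}$ of these. The total exponent is
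$$j(k-j)+(d-j)(N-k-d+j)\le\frac{d(N+1)}2-j^2-(d-j)^2\le\frac{d(N-d+1)}{2}.$$
Summing over $j$ gives (a).

By (a), we have $\pi_M\le16(d+1)q^{-d(N-d-1)/2}$. Also $[G:M]\le4q^{d(N-d)}$. Hence the stabilizers of subspaces contribute at most a constant multiple of
$$\sum_{1\le d\le N/2}(d+1)^5q^{-d(3(N-d)-5)/2}\le\sum_{d\ge1}(d+1)^5q^{-d(3N-10)/4},$$
which tends to $0$.

Now let $M$ be any other maximal subgroup. The centralizer of $X$ in $M_N(\BF_q)$ has dimension $k^2+(N-k)^2\le(N^2+1)/2$, so $|u^G|\ge q^{N^2/2-O(1)}$. By the theorem of Burness, $\pi_M\le q^{-N^2/4+O(N)}$. Since $[G:M]\le q^{N^2}$, each class contributes at most $q^{-N^2/4+O(N)}$. By the bound on the number of classes, the sum of these contributions also tends to $0$, uniformly in $q$. This completes the proof.

\end{document}
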